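\documentclass[aps,prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\db}{\bar\partial}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title{Power-law recurrences in isosceles and right triangular billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every isosceles triangular billiard, including those with all angles irrational with $\pi$, the probability of an excursion of length at least $t$ away from one half of the base is of order $1/t^2$, and the time-averaged position correlation is of order $1/t$, up to a factor $(\log t)^{5/2}$. The same upper bounds hold for the velocity in every right triangle. These are the exponents which Casati and Prosen found numerically in generic triangles. Mixing itself is not proved.
\end{abstract}
\maketitle

Ergodic theory sorts dynamical systems by the way in which they forget their initial conditions, but a place in this hierarchy does not tell how long the forgetting takes. In hyperbolic systems the time scales come from exponential instability. In a polygonal billiard nearby orbits separate only linearly, the entropy vanishes, and it is not obvious that a definite law of relaxation should exist.

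Casati and Prosen \cite{CP} proposed such a law. From simulations of generic triangles, with all angles irrational with $\pi$, they concluded that the motion is mixing, that correlations decay as $1/t$, and that Poincar\'e recurrences decay as $1/t^2$. They could reach no conclusion for isosceles and right triangles. Other simulations of these symmetric tables showed a relaxation so slow that even ergodicity was questioned \cite{WCP,ZSBJ}.

On the mathematical side, ergodicity \cite{KMS} and weak mixing \cite{CF} were first obtained for dense $G_\delta$ sets of polygons. Both have recently been proved for every triangle with an irrational angle \cite{OA}. These theorems give no rate. Power bounds on time averages are known for rational polygons \cite{AF}. For irrational ones Forni and Moll \cite{FM} solved the cohomological equation under a Diophantine condition, but their solutions are in general distributions, which do not bound time averages. We know of no proof of the exponents of Ref.~\cite{CP} in an irrational triangle.

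In this paper we prove these exponents, with matching upper and lower bounds up to a logarithmic factor, for the position in {\em every} isosceles triangle. For the velocity in every right triangle we prove the upper bounds. No arithmetic condition on the angles is needed. This falls short of the full conjecture in two ways: scalene triangles without a right angle are not covered, and the correlation law is obtained for a time average of the correlation function. The recurrence law is obtained without averaging.

We use the coordinates of Ref.~\cite{CP}. One side of the triangle, the base, is the segment $0\le x\le1$ of the horizontal axis, and $\alpha,\beta$ are the angles at its ends. The particle has unit speed. Its collisions with the base define the Poincar\'e map $\cT$ on the rectangle $\Omega$ of pairs $(x,p)$, where $p\in[-1,1]$ is the horizontal velocity. The invariant probability measure is $d\mu=dx\,dp/2$. Orbits that hit a vertex have measure zero and are ignored.

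We call a real observable $a(x,p)$ {\em admissible} if it is a finite sum of products $b_1(x)b_2(p)$ of functions of bounded variation. Examples are the position $x'=2x-1$, the velocity $p$, and the characteristic function of a rectangle. For $a$ of zero mean let $C_a(j)=\int a\,(a\circ\cT^{|j|})\,d\mu$ and $\Sigma_t=\sum_{j=0}^{t-1}a\circ\cT^j$. The time-averaged correlation is
\begin{equation}
\bar C_a(t)=\frac1{t^2}\sum_{|j|<t}(t-|j|)\,C_a(j)=\frac1{t^2}\int\Sigma_t^2\,d\mu .
\end{equation}
For a set $\cA\subset\Omega$, the recurrence probability and its integrated form are
\begin{align*}
P(t)&=\mu\{\xi\in\cA:\ \cT^j\xi\notin\cA\ \text{ for }1\le j\le t\},\\
P_i(t)&=\mu\{\xi\in\Omega:\ \cT^j\xi\notin\cA\ \text{ for }1\le j\le t\}.
\end{align*}
The function $P$ is non-increasing, and by invariance of $\mu$ we have $P(t)=P_i(t)-P_i(t+1)$.

We consider two classes of triangles, each with an involution $\sigma$ of $\Omega$:

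(A) {\em Isosceles} triangles, $\alpha=\beta$, with $\sigma(x,p)=(1-x,p)$. If $\alpha/\pi$ is irrational, so are all three angles. In the mechanical model of Ref.~\cite{CP} the acute ones describe three particles on a ring, two of equal mass. Then $x$ is the position of the third particle relative to these two when they collide.

(B) {\em Right} triangles, with any side as the base and $\sigma(x,p)=(x,-p)$. They describe two particles between hard walls.

Below, $K$ and $c$ denote positive constants. They may depend on the table and the observable, but not on time, Fourier indices or truncation parameters.

\medskip
\noindent{\bf Theorem 1.} {\em Take any triangle of class} (A) {\em or} (B). {\em Let $a$ be admissible with $a\circ\sigma=-a$, and let $\cA$ be a finite union of rectangles such that $\cA\cup\sigma\cA$ has full measure. Then, for $t\ge2$,
\begin{equation}
\bar C_a(t),\ P_i(t)\le K\frac{(\log t)^{5/2}}{t},\quad
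P(t)\le K\frac{(\log t)^{5/2}}{t^2}.
\label{upper}
\end{equation}
In class} (A), {\em with $a=x'$ and $\cA=\{x<1/2\}$, one also has}
\begin{equation}
\bar C_a(t),\ P_i(t)\ge \frac ct,\qquad P(t)\ge\frac c{t^2}.
\label{lower}
\end{equation}

In class (B) the theorem applies to $a=p$ and $\cA=\{p>0\}$, the observable and the half-space used in Ref.~\cite{CP}.

Two copies of an isosceles triangle, or four copies of a right triangle, form a rhombus. We shall deduce (\ref{upper}) from a statement on the flow in an arbitrary parallelogram. We write the position as a complex number $z$ and the direction as an angle $\theta$.

\medskip
\noindent{\bf Theorem 2.} {\em Let $D$ be any parallelogram centered at $z=0$, with billiard flow $\Phi_s$ and normalized Liouville measure $m$. Let $f$ be bounded and measurable, with
\begin{equation}
f(-z,\theta)=-f(z,\theta),
\label{odd}
\end{equation}
and with variation in $\theta$ bounded uniformly in $z$. Then, for $T\ge2$,
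\begin{equation}
\int\Big|\int_0^T f\circ\Phi_s\,ds\Big|^2dm\le K\,T(\log T)^{5/2}.
\label{flow}
\end{equation}
If $f$ is uniformly Lipschitz in $\theta$, the exponent $5/2$ can be replaced by $1/2$.}
\medskip

The plan is to write $f$ as the time derivative of a function $w$ plus a small remainder, constructing $w$ one angular harmonic at a time. The expansion in harmonics goes back to Guillemin and Kazhdan \cite{GK}, and was developed for flat surfaces with conical points in Refs.~\cite{FM,OA}. The recursion is a form of the Beurling transform used by Paternain, Salo and Uhlmann \cite{PSU}. Its possible obstructions are cohomological. For rational tables it is known that cohomology governs the deviations of time averages \cite{Forni}, and that a symmetry with quotient of genus zero removes the cohomology in one sector \cite{EKZ}. What we add is an explicit solution in that sector, with bounds which are uniform in the harmonic and free of small divisors. There are four steps.

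(i) {\em Unfolding to a cylinder.} Let $R_0,R_1$ be the linear reflections whose axes are parallel to the two pairs of sides of $D$. We refer to these as pair $0$ and pair $1$. The product $\Gamma=R_1R_0$ is a rotation, by an angle $\omega$ say. Form disjoint copies $D_0=D$, $D_1=R_1D$ and $D_{j+2}=\Gamma D_j$, $j\in\mathbb Z$, so that $D_{-1}=R_0D$. Glue $D_0$ to $D_1$ along pair $1$ by $z\sim R_1z$, and $D_0$ to $D_{-1}$ along pair $0$ by $z\sim R_0z$. Extend the gluing by $\Gamma$ and remove the vertices. Chains of this kind are familiar from the study of right triangles \cite{CHK}.

Each side is glued by a translation, so $\theta$, $\partial=\partial/\partial z$ and $\db=\partial/\partial\bar z$ are defined on the whole chain $\tilde S$. The quotient $S=\tilde S/\Gamma$ consists of two copies of $D$. The straight-line flow on its unit tangent bundle $M$ covers the billiard flow two to one. We keep the notation $\Phi_s$, $m$, $f$ for the lifts to $M$. The map $z\to-z$, applied in each $D_j$, respects the gluing. The words {\em even} and {\em odd} refer to this map.

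The set $\{z^2:z\in D\}$ is a Jordan domain. Its boundary consists of two arcs, the images of the two pairs of sides. Map it conformally onto the strip $0<\varphi<\pi$ in the plane of $\zeta=u+i\varphi$, with pair $0$ going to $\varphi=0$ and pair $1$ to $\varphi=\pi$. By Schwarz reflection we obtain an even holomorphic function $\zeta$ on $\tilde S$ with
\begin{equation}
\zeta(\Gamma z)=\zeta(z)+2\pi i .
\label{period}
\end{equation}
It maps $\tilde S$ onto the plane, identifies exactly the points $z$ and $-z$, and has critical points only at the centers of the $D_j$.

Near a vertex $z_0$ of angle $\gamma$, Schwarz reflection shows that $e^{\zeta}$ or $e^{-\zeta}$ is a conformal function of $(z-z_0)^{\pi/\gamma}$ which vanishes at the vertex. Hence $|z-z_0|$ and $|dz/d\zeta|$ are both comparable to $e^{-\gamma|u|/\pi}$ there.

Fix small discs $B$ about the centers, such that the doubled discs $2B$ lie inside the parallelograms. Outside the discs $B$,
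\begin{equation}
|dz/d\zeta|^2\le Ke^{-c|u|}.
\label{density}
\end{equation}
Let $S_L$ be the part of $S$ where $|u|\le L$. We take $L\ge1$ large enough that it contains the discs $2B$. It is a compact surface with smooth boundary, and every point outside it lies within distance $Ke^{-cL}$ of a vertex.

A function on $M$ is a series $\sum_n w_n(z)e^{in\theta}$ in which $w_n(\Gamma z)=e^{-in\omega}w_n(z)$. We say that such a $w_n$ has {\em order} $n$. The operator $\partial$ raises the order by one and $\db$ lowers it by one. Both exchange even and odd functions. The derivative along the flow is $X=e^{i\theta}\partial+e^{-i\theta}\db$, so that
\begin{equation}
(Xw)_n=\partial w_{n-1}+\db w_{n+1}.
\label{X}
\end{equation}
From now on $\|\cdot\|$ is the $L^2$ norm over $S_L$, or over the part $M_L$ of $M$ above it.

(ii) {\em Solution for one harmonic.} We claim that for every odd $g\in L^2(S_L)$ of order $n-1$ there is an even $h\in H^1(S_L)$ of order $n$ such that
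\begin{equation}
\db h=g,\qquad \|\partial h\|\le\|g\|,\qquad \|h\|^2\le KL\|g\|^2 .
\label{step}
\end{equation}
It is essential that the middle inequality has constant one, since it will be iterated.

The derivative $\zeta'$ is odd, so $G=g/\overline{\zeta'}$ is even and is a function of $\zeta$. By (\ref{period}) it is multiplied by $e^{-in\omega}$ under $\varphi\to\varphi+2\pi$. We seek $h=H(\zeta)$ with the same multiplier, and expand
\[
G=\sum_k G_k(u)e^{ik\varphi},\qquad H=\sum_k H_k(u)e^{ik\varphi},
\]
where $k$ runs over $\mathbb Z-n\omega/2\pi$. By conformal invariance, the norms $\|g\|$, $\|\db h\|$, $\|\partial h\|$ equal the $L^2(du\,d\varphi)$ norms of $G$, $\partial_{\bar\zeta}H$, $\partial_\zeta H$ over $[-L,L]\times[0,2\pi]$, up to one common factor.

It is enough to treat finite sums with smooth $G_k$, for which $h$ will be smooth. The general case then follows from (\ref{step}) by a limit in $H^1$.

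The operators $2\partial_{\bar\zeta}$ and $2\partial_\zeta$ send $H_k$ to $H_k'-kH_k$ and $H_k'+kH_k$. The equation $\db h=g$ is therefore $H_k'-kH_k=2G_k$. We solve it with boundary conditions of Atiyah--Patodi--Singer type \cite{APS}:
\begin{align*}
H_k(u)&=-2\int_u^L e^{k(u-v)}G_k(v)\,dv\qquad(k\ge0),\\
H_k(u)&=2\int_{-L}^u e^{k(u-v)}G_k(v)\,dv\qquad(k<0).
\end{align*}
Since $H_k(L)=0$ for $k\ge0$ and $H_k(-L)=0$ for $k<0$,
\begin{multline*}
\int_{-L}^L\big(|H_k'-kH_k|^2-|H_k'+kH_k|^2\big)\,du\\
=2k\big(|H_k(-L)|^2-|H_k(L)|^2\big)\ge0 .
\end{multline*}
Summing over $k$ gives $\|\partial h\|\le\|g\|$.

The exponentials in the two integrals are at most one. Thus $|H_k(u)|^2\le 8L\int|G_k|^2dv$, however small $k$ may be, and
\[
\sup_{|u|\le L}\int_0^{2\pi}|H(u+i\varphi)|^2d\varphi\le KL\|g\|^2 .
\]
With (\ref{density}) this bounds the integral of $|h|^2$ outside the discs $B$ by $KL\|g\|^2$. Inside them we use the Poincar\'e inequality
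\[
\int_B|h|^2\le K\int_{2B}|\nabla h|^2+K\int_{2B\setminus B}|h|^2,
\]
together with $\|\nabla h\|^2=2\|\partial h\|^2+2\|\db h\|^2\le4\|g\|^2$. This proves (\ref{step}).

(iii) {\em Summation of the harmonics.} By (\ref{odd}) all coefficients $f_n$ are odd. By bounded variation, $\|f_n\|\le K/(1+|n|)$. Fix an integer $N\ge1$. Let $f^N$ be the sum of the harmonics of $f$ with $|n|\le N$, and put $\Lambda=\sum_{|n|\le N}\|f_n\|$.

Set $h_n=0$ for $n\le-N$. For $n=-N,-N+1,\dots$ use step (ii) to solve
\begin{equation}
\db h_{n+1}=f^N_n-\partial h_{n-1}.
\label{rec}
\end{equation}
This is possible because, by induction, the right side is odd and of order $n$. For $n<-N$ the equation holds trivially. From (\ref{step}),
\[
\|\partial h_{n+1}\|\le\|\db h_{n+1}\|\le\|f_n^N\|+\|\partial h_{n-1}\| .
\]
Hence, for all $n$,
\[
\|\partial h_n\|\le\Lambda,\qquad \|h_n\|^2\le KL\Lambda^2 .
\]

Let $\chi_n$ equal $1$ for $n\le N+1$ and $0$ for $n\ge2N+1$, and let it be linear in between. Define
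\[
w=\sum_n\chi_nh_ne^{in\theta}.
\]
There are at most $3N$ terms, so $\|w\|^2\le KNL\Lambda^2$. By (\ref{X}) and (\ref{rec}),
\[
(Xw)_n=f_n^N+(\chi_{n-1}-\chi_{n+1})\,\partial h_{n-1}.
\]
The last term vanishes except for $N+1$ values of $n$, and its norm is at most $2\Lambda/N$. Different harmonics are orthogonal. Therefore the remainder $r=f-Xw$ on $M_L$ satisfies
\[
\|r\|^2\le\frac{16\Lambda^2}{N}+2\sum_{|n|>N}\|f_n\|^2 .
\]

Now take $L=K\log T$, with $K$ so large that the complement of $S_L$ lies within distance $\delta=T^{-2}$ of the vertices. Take $N=\lceil T/\sqrt L\rceil$. Then $\Lambda\le K\log T$, the last sum is at most $K/N$, and
\begin{equation}
\|w\|^2+T^2\|r\|^2\le K\,T(\log T)^{5/2}.
\label{wr}
\end{equation}
If $f$ is Lipschitz in $\theta$, then $\sum_n n^2\|f_n\|^2\le K$. In that case $\Lambda\le K$, and (\ref{wr}) holds with exponent $1/2$.

Finally, we replace the finitely many $h_n$ by smooth functions of the same orders, close to them in $H^1(S_L)$, and redefine $r=f-Xw$. This preserves (\ref{wr}). We extend $w$ and $r$ by zero outside $M_L$.

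(iv) {\em Integration along orbits.} Let $\cB$ be the set of points whose orbit comes within distance $\delta$ of a vertex during $[0,T]$. Such an orbit is within $2\delta$ of a vertex at one of the times $0,\delta,2\delta,\dots\le T$. By invariance of $m$,
\begin{equation}
m(\cB)\le K(T/\delta+1)\,\delta^2\le K/T .
\label{bad}
\end{equation}
For $y\notin\cB$ the orbit stays in $M_L$, where $w$ is smooth. So for every $t\le T$,
\begin{equation}
\int_0^tf(\Phi_sy)\,ds=w(\Phi_ty)-w(y)+\int_0^tr(\Phi_sy)\,ds .
\label{cob}
\end{equation}
For $t=T$ the $L^2$ norm of the right side is at most $2\|w\|+T\|r\|$. The set $\cB$ contributes at most $T^2\sup|f|^2\,m(\cB)\le KT$ to the left side of (\ref{flow}). Together with (\ref{wr}), this proves Theorem 2.

We now return to the Poincar\'e map of a triangle, and use $\Phi_s$ and $m$ for the triangle as well. Two elementary facts are needed.

First, the number of collisions in a unit time is bounded. Indeed, a sufficiently short piece of orbit meets at most two sides, and an orbit in a wedge of angle $\gamma$ makes at most $\pi/\gamma+1$ collisions. Since $dm$ is proportional to $dx\,dp\,ds$ in flow coordinates, it follows that for every measurable $Q\ge0$,
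\begin{equation}
\int_\Omega\int_0^1Q(\Phi_s\xi)\,ds\,d\mu(\xi)\le K\int Q\,dm .
\label{thick}
\end{equation}

Second, the time between two collisions with the base is at most $\tau$, twice the diameter of the triangle. Indeed, such a piece of orbit unfolds, about the opposite vertex, to a segment in a disc of radius $\tau/2$.

Given $a$ as in Theorem 1, define on the phase space of the triangle
\[
F(y)=\tfrac12\sum_{|s_j|\le1}a(x_j,p_j),
\]
where $(x_j,p_j)$ are the base collisions of the orbit of $y$ and $s_j$ are their times. This function is bounded.

Its variation in $\theta$ is also uniformly bounded. Only finitely many sequences of sides can precede a term of the sum, forward or backward in time. Fix the position and one such sequence. After unfolding, the corresponding rays are those which cross a given list of segments, so their directions form an interval. On this interval $x_j$ and $p_j$ are monotone, and the condition $|s_j|\le1$ selects a subinterval. Since $a$ is admissible, each sequence contributes a bounded variation.

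Extend $F$ by reflections to a function $f$ on the phase space of the rhombus. Its center is the midpoint of the base in class (A), and the vertex of the right angle in class (B). The map $(z,\theta)\to(-z,\theta)$ descends to the triangle as follows.

In class (A) it becomes the mirror symmetry combined with reversal of the velocity. It turns a collision $(x,p)$ at time $s$ into $(1-x,p)$ at time $-s$.

In class (B) it becomes the reversal of the velocity. It turns a collision $(x,p)$ at time $s$ into $(x,-p)$ at time $-s$.

In both cases $a\circ\sigma=-a$ gives (\ref{odd}), and the construction above applies to $f$.

Take $T=\tau t$. Almost every point of the phase space of the triangle has four or eight lifts to $M$. Let $W$ and $R$ be the sums of $|w|$ and of $|r|$ over these lifts. They obey (\ref{wr}) with another constant. The image of $\cB$, which we denote by the same letter, obeys (\ref{bad}).

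For $\xi\in\Omega$ let $s_t\le T$ be the time of the $t$-th return to the base, and put $y=\Phi_s\xi$ with $0\le s\le1$. Then $\Phi_{s_t}y=\Phi_s\cT^t\xi$. The integral of $F$ along the orbit of $y$ over $[0,s_t]$ differs from $\Sigma_t(\xi)$ only through collisions within time $2$ of the two ends, hence by a bounded amount. For $y\notin\cB$, Eq.~(\ref{cob}) gives
\begin{multline*}
|\Sigma_t(\xi)|\le K+W(\Phi_s\xi)+W(\Phi_s\cT^t\xi)\\
+\int_0^TR(\Phi_{s+s'}\xi)\,ds' .
\end{multline*}
For $y\in\cB$ we use $|\Sigma_t|\le Kt$. We square, integrate over $\xi$ and $s$, and apply (\ref{thick}) and the invariance of $\mu$ and $m$. By (\ref{wr}) and (\ref{bad}),
\[
\int\Sigma_t^2\,d\mu\le K\big(1+\|W\|^2+T^2\|R\|^2+t\big)\le Kt(\log t)^{5/2}.
\]
This is the bound on $\bar C_a$ in (\ref{upper}).

For the recurrences, let $E=\Omega\setminus\cA$ and choose $a=1_E-1_{\sigma E}$. This observable is admissible and changes sign under $\sigma$. It equals $1$ almost everywhere on $E$, because $E\cap\sigma E$ has measure zero. Thus $\Sigma_t=t$ on almost every orbit which spends $t$ consecutive steps in $E$, and $P_i(t)\le\bar C_a(t)$. Since $P$ is non-increasing,
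\[
tP(2t)\le P_i(t)-P_i(2t)\le P_i(t).
\]
This completes the proof of (\ref{upper}).

The lower bounds come from a family of periodic orbits, as the heuristic argument of Ref.~\cite{CP} suggests. In class (A), start from $x=1/2$ toward the left, at the angle $\psi_0=\pi/2-\alpha$ with the base. The particle meets the left side perpendicularly, at distance $(\cos\alpha)/2$ from the origin. This is less than the length $1/(2\cos\alpha)$ of that side. The particle then returns to $x=1/2$ and repeats the motion on the right.

There is therefore a $d>0$ with the following property. Every orbit which leaves the base with $|x-1/2|\le d$, to the left or to the right, at an angle $\psi$ with $|\psi-\psi_0|\le d$, hits the corresponding side once and then the base.

Start such an orbit to the left from $x_0$, and unfold it across that side. We obtain a triangle with angles $2\alpha$, $\psi$ and $\psi'=2\psi_0-\psi$. The particle next leaves the base to the right at angle $\psi'$, and after one more step it leaves to the left at angle $\psi$ again. The law of sines gives
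\[
x_1=\kappa x_0,\qquad 1-x_2=\frac{1-x_1}{\kappa},\qquad \kappa=\frac{\sin\psi}{\sin\psi'} .
\]
For $\kappa>1$, each step increases $x$ by at most $\kappa-1$. At $\psi=\psi_0$ we have $\kappa=1$ and $d\kappa/d\psi=2\tan\alpha>0$, so near this point $\mu$ is comparable to $dx\,d\kappa$.

Consider the orbits with $1<\kappa<1+d'/t$, where $d'\le d/4$ is small enough to ensure $|\psi-\psi_0|\le d$. Over $t$ steps they drift by at most $d'$.

Those with $1/(2\kappa)<x_0<1/2$ start in $\cA=\{x<1/2\}$ and spend the next $t$ steps outside it. Their measure is at least $c/t^2$. Hence $P(t)\ge c/t^2$, and $P_i(t)\ge\sum_{t'\ge t}P(t')\ge c/t$.

Those with $d/4<x_0-1/2<d/2$ have $\Sigma_t\ge dt/2$ for $a=x'$. Their measure is at least $c/t$, so $\bar C_{x'}(t)\ge c/t$. This proves (\ref{lower}), and with it Theorem 1.

In every isosceles triangle we have thus obtained $P(t)=t^{-2+o(1)}$, $P_i(t)=t^{-1+o(1)}$ and $\bar C_{x'}(t)=t^{-1+o(1)}$. The last set of orbits, together with Chebyshev's inequality, also determines the large deviations of the position. For small fixed $\epsilon>0$, the probability that its time average over $t$ collisions exceeds $\epsilon$ is $t^{-1+o(1)}$. A single family of periodic orbits therefore accounts for the full exponent, and all other sticky orbits together can add at most a factor $(\log t)^{5/2}$.

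It remains to say how much this shows about correlations at individual times. For the observables of Theorem 1, it excludes an asymptotic law $C_a(t)\simeq b\,t^{-\nu}$ with $b\ne0$ and $0\le\nu<1$. For the observables of Theorem 2 that are Lipschitz in $\theta$, even a tail $b/t$ with $b\ne0$ is excluded, since it would make the left side of (\ref{flow}) grow like $T\log T$. Our bounds do not control oscillating terms, or observables of the opposite symmetry. They are therefore compatible with the very slow relaxation reported in Refs.~\cite{WCP,ZSBJ}.

The double of a general triangle has three conical points and no symmetry which reduces it to a cylinder, so step (ii) does not carry over. The power laws in that case, and the mixing property itself, remain open.

\end{document}
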